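\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{Systems of two conservation laws with data of finite $p$-variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyperbolic conservation laws, $p$-variation, sewing lemma with jumps, front tracking}

\begin{abstract}
We extend Glimm's existence theorem, for $2\times2$ hyperbolic systems with monotone characteristic fields, to data of small $p$-variation for every $p<3$. The $p$-variation stays bounded for all times, and the statement is false for $p>3$. The proof replaces the interaction potential by a sewing lemma for paths with jumps.
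\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction and notation}

One-dimensional models of gases, shallow water and elastic bars lead to the Cauchy problem
\begin{equation}\label{cl}
\partial_t u+\partial_x f(u)=0,\qquad u(0,\cdot)=u_0,
\end{equation}
where $u$ takes values in $\R^2$ and $f$ is smooth. We work near a fixed state $\bar u$, under the following assumption.
\begin{itemize}
\item[(H)] Near $\bar u$, the matrix $Df$ has real eigenvalues $\lambda_1<\lambda_2$, with smooth eigenvector fields $r_1,r_2$ such that $\nabla\lambda_i\cdot r_i\ge0$.
\end{itemize}
This covers genuinely nonlinear fields ($\nabla\lambda_i\cdot r_i>0$), linearly degenerate fields ($\nabla\lambda_i\cdot r_i\equiv0$) and the cases in between.

For data of small total variation, $u_0\in V^1$, global solutions go back to Glimm \cite{Gli}. It is natural to ask what remains of his theorem for
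$$
u_0\in V^p,\qquad p>1,
$$
that is, for data of finite $p$-variation. For a single equation the $p$-variation does not increase in time, whatever $p$ is \cite{BGJ}. For a system, each interaction creates new waves. Glimm's potential adds them up in absolute value, and it gives no information when $u_0\notin V^1$. On the other hand, a shock of strength $\sigma$ changes the opposite Riemann invariant only by $O(|\sigma|^3)$, which points to the threshold $p=3$. The best result under (H) that we know of is due to Glass \cite{Gla} and covers $p\le 3/2$. We close the gap, apart from the endpoint.

\begin{thm}(\textbf{Glimm's theorem in $p$-variation})\label{main}
Assume {\rm(H)} and let $1\le p<3$. There are $\vep,C>0$ such that, whenever
$$
\sup|u_0-\bar u|+\|u_0\|_p\le\vep,
$$
problem \eqref{cl} has an entropy solution $u\in C([0,\infty);L^1_{loc})$ with $|u-\bar u|\le C\vep$ and
\begin{equation}\label{mainest}
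\|u(t)\|_p\le C\|u_0\|_p,\qquad \int_\R|u(t,x)-u(s,x)|^p\,dx\le C|t-s|\,\|u_0\|_p^p\qquad(s,t\ge0).
\end{equation}
If $u_0$ also has finite total variation, however large, then $\|u(t)\|_1\le C\|u_0\|_1$ for all $t\ge 0$.
\end{thm}

For $p>3$ the theorem is false (Proposition \ref{sharp}). We do not settle the case $p=3$, we do not treat fields for which $\nabla\lambda_i\cdot r_i$ changes sign, and we make no claim of uniqueness.

\bigskip

The method comes from the work of Friz and Zhang \cite{FZ} on differential equations driven by rough paths with jumps. They read a recursion as a forward equation driven by a step function. A sewing lemma with discontinuous controls then gives estimates that depend on the $p$-variation of the driver and not on the number of steps. The same reading applies to a piecewise constant solution of \eqref{cl}. Along a characteristic of the first family, the Riemann invariant $w$ obeys a recursion driven by the other invariant $z$,
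\begin{equation}\label{rec}
w_{k+1}=w_k+G(w_k,z_k,z_{k+1}-z_k),\qquad G=O(|z_{k+1}-z_k|^3).
\end{equation}
The increment of $w$ is therefore a Riemann sum. Since fronts merge, a later characteristic sees a coarser partition. So the waves created by interactions are differences of Riemann sums along nested partitions. The cubic interaction estimate becomes the hypothesis of the sewing lemma, and the sewing condition is $3/p>1$.

Two things have to be added. First, we need to bound the $p$-variation of the Riemann sums as the partition coarsens (Section \ref{sec:sew}). Second, the driver $z$ is itself unknown and solves an equation driven by $w$. We close this loop by a two-parameter estimate on characteristic rectangles (Section \ref{sec:est}). Section \ref{sec:mini} treats an explicit example, Section \ref{sec:fronts} sets up the interactions, and Section \ref{sec:ft} proves Theorem \ref{main}.

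\bigskip

{\bf Further applications.} The theorem applies to small, compactly supported data that are H\"older continuous of any order above $1/3$. It also applies to small multiples of a Brownian path stopped at a finite time, which lie in $V^p$ only for $p>2$. It has a consequence within the classical $BV$ setting as well. Since $\|u_0\|_{1+\gamma}^{1+\gamma}\le(2\sup|u_0-\bar u|)^\gamma\|u_0\|_1$, we obtain the following.

\begin{coro}(\textbf{large total variation})
Assume {\rm(H)} and let $0<\gamma<2$. If $\sup|u_0-\bar u|^\gamma\,(1+\|u_0\|_1)$ is small enough, then \eqref{cl} has a global entropy solution with $\|u(t)\|_1\le C\|u_0\|_1$.
\end{coro}

Glimm's condition for $2\times2$ systems \cite{Gli} corresponds to $\gamma=1$. The example of Section \ref{sec:mini} rules out $\gamma>2$.

\bigskip

{\bf Comments on literature.} For small $BV$ data, strict hyperbolicity alone suffices \cite{BB}. Beyond $BV$, hypothesis (H) and the problem of propagating $p$-variation under it are those of Glass \cite{Gla}. Existence is known in larger classes in two special cases.

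When both fields are genuinely nonlinear, Glimm and Lax \cite{GL} allow small $L^\infty$ data; see also \cite{BCM}. Their proof rests on decay, which (H) does not provide. For such systems the new part of Theorem \ref{main} is the bound \eqref{mainest} for $3/2<p<3$. When one field is genuinely nonlinear and the other linearly degenerate, Haspot and Junca \cite{HJ} allow one Riemann invariant in $V^3$ and the other in $L^\infty$. For triangular systems of this type, Bourdarias, Choudhury, Guelmame and Junca \cite{BCGJ} showed that $3$ is critical, and Section \ref{sec:mini} is a version of their counterexample. For general systems satisfying (H), existence itself appears to be new for $3/2<p<3$.

Front tracking is due, for two equations, to DiPerna \cite{DiP}; see \cite{Bre}. Labelling waves through their whole history goes back to Liu's wave tracing \cite{Liu}, and is developed in \cite{BM}. Estimates that hold for an arbitrary order of interactions appear in the work of R.~Young \cite{YoR}.

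\subsection{Notations}
For a function $g$ on an interval, or for a finite sequence, we write
$$
\|g\|_p:=\sup_{x_0<\dots<x_n}\Big(\sum_{i=1}^n|g(x_i)-g(x_{i-1})|^p\Big)^{1/p},
$$
and $g\in V^p$ if this is finite. Thus $\|g\|_1$ is the total variation. The $p$-variation on a subinterval $J$ is $\|g\|_{p,J}$. Its $p$-th power is superadditive in $J$. For a solution, $\|u(t)\|_p$ refers to the right-continuous representative.

An {\it entropy solution} is a bounded weak solution with values in a fixed convex neighbourhood of $\bar u$, such that $\partial_t\eta(u)+\partial_xq(u)\le0$ for all $C^2$ pairs $(\eta,q)$ on that neighbourhood with $\eta$ convex and $Dq=D\eta\,Df$.

Outside Section \ref{sec:mini} we fix $p\in[1,3)$ and put
$$
\theta:=4-p>1 .
$$
Constants $C$ depend only on $f$, $\bar u$ and $p$. We often use that $2/p\ge1-1/p$.

\section{A miniature in the triangular case}\label{sec:mini}

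The recursion \eqref{rec} can be seen explicitly in the system
\begin{equation}\label{tri}
\partial_ty+\partial_x(y^2/2)=0,\qquad \partial_tv+\partial_x\big((1+y)v\big)=0,\qquad \bar u=(0,1).
\end{equation}
Here $\lambda_1=y$ is genuinely nonlinear and $\lambda_2=1+y$ is linearly degenerate, so (H) holds. Where $y$ is smooth, $ve^y$ is constant along the characteristics $\dot x=1+y$. At a stationary shock from $y=\beta$ to $y=-\beta$, the flux $(1+y)v$ is continuous. Hence $ve^y$ is multiplied by
\begin{equation}\label{gain}
e^{-2\beta}\,\frac{1+\beta}{1-\beta}\ge e^{2\beta^3/3}.
\end{equation}

\begin{prop}(\textbf{failure for $p>3$})\label{sharp}
Let $p>3$. There are data for \eqref{tri}, with $\sup|u_0-\bar u|+\|u_0\|_p$ arbitrarily small, for which no entropy solution stays in a prescribed bounded set.
\end{prop}

\begin{proof}
Let $0<\vep\le1$ and $M=\lceil\vep^{-(p+3)/2}\rceil$. Put $x_k=(1+\vep)^k$ and $c_k=(x_k+x_{k+1})/2$. For $0\le k<M$ define
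$$
y(t,x)=\frac{x-x_k}{t+x_k}\ \text{ on }[x_k,c_k),\qquad y(t,x)=\frac{x-x_{k+1}}{t+x_k}\ \text{ on }[c_k,x_{k+1}),
$$
and let $y=0$ elsewhere. This is an entropy solution of Burgers' equation, with $|y|\le\vep/2$ and stationary shocks at the points $c_k$. Take $u_0=(y(0,\cdot),1)$. Then $\|u_0\|_p\le\vep(2M+1)^{1/p}\to0$ as $\vep\to0$.

By Kruzhkov's uniqueness theorem \cite{Kru}, the first component of any entropy solution is $y$. The equation for $v$ is then linear. Its coefficient is piecewise smooth, with discontinuities transversal to the characteristics, so $v$ is determined by the two rules above. A characteristic starting in $(0,1)$ has speed at least $1/2$. It reaches $c_k$ before time $3x_k$, when $\beta\ge\vep/8$. By \eqref{gain}, $v\ge\exp(cM\vep^3)$ on an open set, with an absolute constant $c>0$. Finally $M\vep^3\to\infty$.
\end{proof}

\section{Sewing along nested partitions}\label{sec:sew}

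Let $m_1,\dots,m_n\ge0$. Put $m(i,j)=m_{i+1}+\dots+m_j$, $M=m(0,n)$ and $m_*=\max_i m_i$. Since $\sum m_i^\theta\le m_*^{\theta-1}M$, we have
$$
M^\theta-\sum_im_i^\theta\ge M\big(M^{\theta-1}-m_*^{\theta-1}\big)\ge\min(1,\theta-1)\,M^{\theta-1}(M-m_*).
$$
As $\theta-1=3-p$, this gives
\begin{equation}\label{elem}
(M-m_*)^{1/p}M^{2/p}\le C\Big(M^\theta-\sum_im_i^\theta\Big)^{1/p}M^{1-1/p}.
\end{equation}

The hypothesis of the next lemma has the product form of \cite[Section 2]{FZ}, with one factor for each of the two adjacent intervals. This is what makes it useful when a single jump carries most of the mass.

\begin{lem}(\textbf{sewing with a coarsening gain})\label{sew}
Let $\Xi_{i,j}$, $0\le i\le j\le n$, be real numbers with $\Xi_{i,i}=0$ and
$$
|\Xi_{i,k}-\Xi_{i,j}-\Xi_{j,k}|\le\big(m(i,j)\,m(j,k)\,m(i,k)\big)^{1/p}\qquad(i\le j\le k).
$$
Then
$$
\Big|\Xi_{0,n}-\sum_{i=1}^n\Xi_{i-1,i}\Big|\le C\Big(M^\theta-\sum_im_i^\theta\Big)^{1/p}M^{1-1/p}.
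$$
\end{lem}

\begin{proof}
We first use L.~C.~Young's argument \cite{YoL}. In a partition of $[i,j]$ into $r\ge2$ intervals, some two adjacent intervals have total mass at most $2m(i,j)/(r-1)$. Removing their common endpoint changes the Riemann sum by at most $(2m(i,j)/(r-1))^{3/p}$. Since $3/p>1$, successive removals give
\begin{equation}\label{young}
\Big|\Xi_{i,j}-\sum_{i<k\le j}\Xi_{k-1,k}\Big|\le C\,m(i,j)^{3/p}.
\end{equation}
Now choose $l$ with $m_l=m_*$. Both $m(0,l-1)$ and $m(l,n)$ are at most $M-m_*$. Two applications of the hypothesis give
$$
|\Xi_{0,n}-\Xi_{0,l-1}-\Xi_{l-1,l}-\Xi_{l,n}|\le2(M-m_*)^{1/p}M^{2/p}.
$$
Apply \eqref{young} on $[0,l-1]$ and on $[l,n]$, and conclude by \eqref{elem}.
\end{proof}

\begin{rem}
Let $\mathcal P_0\supset\mathcal P_1\supset\cdots$ be partitions of $[0,n]$, with Riemann sums $S_k$. Put $\Phi_k=\sum_{[i,j]\in\mathcal P_k}m(i,j)^\theta$. The lemma and H\"older's inequality give $|S_{k+1}-S_k|^p\le C(\Phi_{k+1}-\Phi_k)M^{p-1}$. This telescopes to $\sum_k|S_{k+1}-S_k|^p\le CM^3$. The quantity $\Phi$ will play the role of the interaction potential.
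\end{rem}

\section{Fronts and their interactions}\label{sec:fronts}

\subsection{Wave curves}
Choose Riemann coordinates $(w,z)$ vanishing at $\bar u$, so that $\nabla w\cdot r_2=\nabla z\cdot r_1=0$. By (H) we may fix their signs so that
\begin{equation}\label{mono}
\partial_w\lambda_1\ge0\ge\partial_z\lambda_2 .
\end{equation}
The reflection $x\mapsto-x$ then exchanges the two families and the two coordinates. We usually treat only one of two such {\it mirror} cases. In Sections \ref{sec:fronts} and \ref{sec:est} a state is a point $u=(w,z)$, with $|u|=|w|+|z|$. The change of variables affects all variation norms only by constant factors.

We use the following result of Lax, which needs only strict hyperbolicity \cite[Section 8.2]{Daf}. The nearby states joined to $u$ by a Rankine--Hugoniot discontinuity of family $i$ form a smooth curve. This curve depends smoothly on $u$, and has second order contact at $u$ with the integral curve of $r_i$. So the two curves are
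$$
\sigma\mapsto u+(\sigma,\sigma^3g_1(u,\sigma)),\qquad \tau\mapsto u+(\tau^3g_2(u,\tau),\tau),
$$
with $g_1,g_2$ smooth. Put $G_i(u,\sigma)=\sigma^3g_i(u,\sigma)$ for $\sigma<0$, and $G_i(u,\sigma)=0$ for $\sigma\ge0$. After multiplication by cut-off functions equal to $1$ near the origin, the $G_i$ are defined on $\R^2\times\R$ and satisfy
\begin{equation}\label{G}
|G_i|+|\nabla_uG_i|\le C|\sigma|^3,\qquad|\partial_\sigma G_i|\le\min(C\sigma^2,\tfrac12),\qquad|\partial_\sigma^2G_i|\le C|\sigma|.
\end{equation}
The solutions we construct will never see the cut-offs. From \eqref{G}, with $\rho=\max(|\sigma|,|\sigma'|)$,
\begin{align}
|G_i(u,\sigma)-G_i(u',\sigma')|&\le C\rho^3|u-u'|+C\rho^2|\sigma-\sigma'|,\label{Glip}\\
|G_i(u,\sigma+\sigma')-G_i(u,\sigma)-G_i(u',\sigma')|&\le C\rho\,|\sigma\sigma'|+C|u-u'||\sigma'|^3.\label{Gadd}
\end{align}

A pair of left and right states $(u_l,u_r)$ is a {\it $1$-front of strength $\sigma$}, respectively a {\it $2$-front of strength $\tau$}, if
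$$
u_r=u_l+(\sigma,G_1(u_l,\sigma)),\qquad\text{respectively}\qquad u_l=u_r+(G_2(u_r,\tau),\tau).
$$
A front is a {\it shock} if its strength is negative, and an {\it expansion} otherwise. It is {\it null} if its strength is zero.

Any two states $u_l,u_r$ are joined by a unique $1$-front followed by a $2$-front. Indeed, their strengths must solve
\begin{equation}\label{RP}
\sigma=w_r-w_l+G_2(u_r,\tau),\qquad\tau=z_l-z_r+G_1(u_l,\sigma),
\end{equation}
which is a contraction by \eqref{G}. Moreover $|\sigma|+|\tau|\le2|u_r-u_l|$. We call these two fronts the solution of the Riemann problem.

\subsection{Strings, moves and histories}

\begin{defi}
A {\it string} is a finite sequence of states in which any two neighbours form a front of a specified family. A {\it move} replaces two adjacent fronts by the solution of the Riemann problem for their outer states. There are three kinds of move.
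\begin{itemize}
\item In a {\it crossing}, the incoming fronts are a $2$-front on the left and a $1$-front on the right.
\item In a {\it $2$-merge}, both are $2$-fronts. The outgoing $1$-front is called {\it reflected}. If its strength $\sigma$ is positive, it may be subdivided into a {\it fan} of $1$-fronts with strengths $\sigma_1,\dots,\sigma_k\ge0$ adding up to $\sigma$.
\item A {\it $1$-merge} is the mirror image of a $2$-merge.
\end{itemize}
A {\it history} is a finite sequence of strings, each obtained from the previous one by a move.
\end{defi}

Positions and speeds play no role in this definition.

\begin{lem}(\textbf{interaction estimates})\label{inter}
Suppose that the incoming strengths are small enough.
\begin{enumerate}
\item[(i)] In a crossing, the strengths $\sigma,\tau$ become $\sigma',\tau'$ with $|\sigma'-\sigma|\le C|\sigma||\tau|^3$ and $|\tau'-\tau|\le C|\tau||\sigma|^3$.
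\item[(ii)] In a $2$-merge of strengths $\tau_1,\tau_2$, the total reflected strength $\sigma$ and the outgoing $2$-strength $\tau$ satisfy
$$
|\sigma|\le C|\tau_1\tau_2|(|\tau_1|+|\tau_2|),\qquad|\tau-\tau_1-\tau_2|\le|\sigma|/2 .
$$
In particular, if one incoming front is a shock, then $\tau$ is smaller than the strength of the other one.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u_0$ be the incoming middle state. In a crossing, \eqref{RP} reads
$$
\sigma'-\sigma=G_2(u_r,\tau')-G_2(u_0,\tau),\qquad\tau'-\tau=G_1(u_l,\sigma')-G_1(u_0,\sigma).
$$
Hence $|\sigma'-\sigma|\le C|\sigma||\tau|^3+\frac12|\tau'-\tau|$, and symmetrically. So both differences are at most $|\sigma\tau|$. Inserting this in \eqref{Glip} proves (i).

In a $2$-merge, with $\tau_1$ the strength of the right front, \eqref{RP} reads
$$
\sigma=G_2(u_r,\tau)-G_2(u_r,\tau_1)-G_2(u_0,\tau_2),\qquad\tau=\tau_1+\tau_2+G_1(u_l,\sigma).
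$$
So $|\tau-\tau_1-\tau_2|\le|\sigma|/2$. Replacing $\tau$ by $\tau_1+\tau_2$ in the first equation costs at most $|\sigma|/4$, and \eqref{Gadd} gives the bound on $\sigma$. The last claim follows from $|\sigma|\le\min(|\tau_1|,|\tau_2|)$.
\end{proof}

It is convenient to regard each reflected front as present from the start, with strength zero. A {\it padded $2$-merge} is a $2$-merge with $k$ reflected fronts ($k=1$ if there is no fan) which at the same time removes $k$ null $1$-fronts standing immediately to the right of the merging pair. Padded $1$-merges are the mirror images. A {\it padded history} uses only crossings and padded merges.

\begin{lem}(\textbf{padding})\label{pad}
Every history can be turned into a padded one by inserting null fronts in its strings and fans, and by adding crossings in which at least one front is null.
\end{lem}

\begin{proof}
By uniqueness in \eqref{RP}, a crossing with a null front only exchanges the order of the two fronts. So it can always be undone.

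We use induction on the number of moves. Pad the history that starts after the first move. By mirror symmetry, assume that the first move is a crossing or a $2$-merge. Its output is a block of $1$-fronts followed by one $2$-front, and the padding may have inserted null fronts inside this block. By undoing crossings, move the inserted $2$-fronts out of the block to the left. Then move the inserted $1$-fronts that lie to the right of all the original $1$-fronts out of the block to the right. Any remaining inserted fronts are $1$-fronts inside the fan, and we count them as members of it. Now undo the first move. If it is a merge, insert the required null $1$-fronts to the right of the merging pair.
\end{proof}

\section{The $p$-variation estimate}\label{sec:est}

\begin{thm}(\textbf{a priori estimates for histories})\label{apriori}
There are $\vep_0,C>0$ such that the following hold for every history whose first string has $p$-variation $V\le\vep_0$.
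\begin{enumerate}
\item[(i)] Every string has $p$-variation at most $CV$.
\item[(ii)] Let $\Sigma$ be the sum of the absolute strengths in the first string. The same sum for any later string is at most $3\Sigma$. So is the sum of the absolute strengths of all reflected fronts.
\item[(iii)] Suppose that two expansions never merge. Suppose also that all expansions in the first string, and all reflected expansions when they are created, have strength at most $\delta$. Then all expansions have strength at most $2\delta$.
\end{enumerate}
\end{thm}

By Lemma \ref{pad} we may assume, throughout this section, that the history is padded. We may also assume that its first string has $n_1\ge1$ fronts of the first family and $n_2\ge1$ of the second.

\subsection{The characteristic diagram}
Draw the first string as a staircase from $(0,n_2)$ to $(n_1,0)$. A $1$-front is a unit step to the right, and a $2$-front is a unit step down. The states sit at the endpoints of the steps. Each move replaces the left and lower sides of a rectangle, called its {\it face}, by the upper and right sides. Thus every string is a staircase, whose steps may be longer than one.

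In a $2$-merge, the left side of the face consists of the two merging fronts, and the right side is the merged front. The lower side consists of $k$ null fronts, with endpoints at abscissae $a_0<\dots<a_k$. We give the reflected fronts on the upper side the same abscissae. We also draw the vertical segments at $a_1,\dots,a_{k-1}$ across the face and call them {\it bridges}. They cut the face into $k$ {\it columns}. A $1$-merge is drawn in the same way, reflected in the diagonal.

\begin{center}
\begin{tikzpicture}[scale=0.9]
\draw[thick] (0,0) rectangle (3.6,2);
\draw[dashed] (1.2,0)--(1.2,2) (2.4,0)--(2.4,2);
\draw (-1.2,0)--(0,0) (-1.2,0.8)--(0,0.8) (-1.2,2)--(0,2);
\foreach \x in {0,1.2,2.4,3.6}{\fill (\x,0) circle(1.6pt); \fill (\x,2) circle(1.6pt);}
\fill (0,0.8) circle(1.6pt);
\node[left] at (0,0.4) {$\tau_1$}; \node[left] at (0,1.4) {$\tau_2$};
\node[right] at (3.6,1) {$\tau$};
\node[above] at (0.6,2) {$\sigma_1$}; \node[above] at (1.8,2) {$\sigma_2$}; \node[above] at (3,2) {$\sigma_3$};
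\node[below] at (0,0) {$a_0$}; \node[below] at (1.2,0) {$a_1$}; \node[below] at (2.4,0) {$a_2$}; \node[below] at (3.6,0) {$a_3$};
\end{tikzpicture}
\end{center}

Finally we fill the region between the axes and the first staircase with the unit lattice. Its edges not on the staircase are called {\it idle}. We assign states to the new lattice points by requiring that $w$ be constant along vertical idle edges and $z$ along horizontal ones. In particular, $(w(a,0))_a$ is a subsequence of the $w$-values in the first string.

A move only prolongs segments that end on the current staircase. By induction on the number of moves, the diagram has the following properties, and their mirror images.
\begin{itemize}
\item[(D1)] For each integer $a\in[0,n_1]$, the vertical segments at abscissa $a$ form a single segment issuing from $(a,0)$. We call it a {\it $1$-line}. The horizontal {\it $2$-lines} issue from the points $(0,b)$. The points carrying states are exactly the intersections of a $1$-line with a $2$-line. We call them {\it vertices}, and write $u(a,b)$ for the state at $(a,b)$.
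\item[(D2)] An edge of a $1$-line, that is, a segment between consecutive vertices, is a $2$-front, a bridge, or idle. Nothing is drawn inside the face of a $2$-merge except its bridges.
\item[(D3)] A $2$-line ends either on the last staircase, or at the vertex between the two incoming fronts of a $2$-merge.
\end{itemize}

Along an edge of a $1$-line, with lower state $u$ and upper state $u'$, we write
\begin{equation}\label{defect}
w'-w=G_2(u,z'-z)+e .
\end{equation}
The {\it defect} $e$ vanishes on a $2$-front, and equals $-G_2(u,z'-z)$ on an idle edge. On the bridge at $a_j$ it is
\begin{equation}\label{bridge}
e=-(\sigma_{j+1}+\dots+\sigma_k).
\end{equation}
Indeed, this bridge has the same lower state as the merged front. Its upper state differs from that of the merged front by $(e,0)$.

\subsection{Controls}
For $a<a'$, let $D_1(a,a')$ be the maximum of $|w(a',b)-w(a,b)|$ over all $b$ for which both points are vertices. Let
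$$
K_1:=\max_{a^0<\dots<a^n}\Big(\sum_iD_1(a^{i-1},a^i)^p\Big)^{1/p}.
$$
Define $D_2,K_2$ in the mirror way, from the increments of $z$ along $1$-lines, and put $K=\max(K_1,K_2)$. The aim is to prove $K\le2V$.

Let $\omega(a)$ be the quantity $K_1^p$ computed over $[0,a]$. Then $D_1(a,a')^p\le\omega(a')-\omega(a)$. Normalise these increments and average with the uniform distribution. This gives a probability measure $\mu_1$ on $[0,n_1]$, with positive density, such that
$$
D_1(a,a')\le2K\mu_1([a,a'])^{1/p}.
$$
Define $\mu_2$ on $[0,n_2]$ likewise. Below, $K_*\in(0,1]$ is a small constant depending only on $f,\bar u,p$.

\begin{lem}(\textbf{increments along lines})\label{lines}
Let $K\le K_*$. If $(a,b)$ and $(a,b')$ are vertices and $I=[b,b']$, then
$$
|z(a,b')-z(a,b)|\le2K\mu_2(I)^{1/p},\qquad|w(a,b')-w(a,b)|\le CK^3\mu_2(I)^{3/p}.
$$
The mirror statement holds along $2$-lines.
\end{lem}

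\begin{proof}
The first bound holds by construction. For a single edge, the second follows from \eqref{defect} and \eqref{G}. In the case of a bridge we also use \eqref{bridge} and Lemma \ref{inter}(ii). Sum over the edges, using $3/p\ge1$.
\end{proof}

We now define an absolutely continuous measure $\Omega$ on $[0,n_1]\times[0,n_2]$, as the sum of the following.
\begin{enumerate}
\item[(a)] The product $\mu_1\otimes\mu_2$.
\item[(b)] For each $2$-front $\{a\}\times I$ of the first string with $a\ge1$, the mass $\mu_2(I)$ spread over $[a-1,a]\times I$.
\item[(c)] For each $2$-merge, with incoming fronts over the intervals $I',I''$, the mass
$$
\gamma=\mu_2(I'\cup I'')^\theta-\mu_2(I')^\theta-\mu_2(I'')^\theta
$$
spread over its face. If there is a fan, the $j$-th column receives the fraction $\sigma_j/\sigma$.
\item[(d)] The mirror images of (b) and (c).
\end{enumerate}
The sum of $\mu_2(I)^\theta$ over the $2$-fronts of a string lies in $[0,1]$. It increases by $\gamma$ at a $2$-merge and is unchanged by the other moves. So (c) has total mass at most $1$, and $\Omega$ has total mass at most $5$.

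Let $K\le K_*$ and $I=I'\cup I''$. By Lemma \ref{inter}(ii), Lemma \ref{lines} and \eqref{elem}, the reflected strength satisfies $|\sigma|\le CK^3\gamma^{1/p}\mu_2(I)^{1-1/p}$. Since $\lambda\le\lambda^{1/p}$ on $[0,1]$, it follows that
\begin{equation}\label{columns}
\Big|\sum_{j\in Q}\sigma_j\Big|\le CK^3\,\Omega(Q)^{1/p}\mu_2(I)^{1-1/p}
\end{equation}
for every union $Q$ of columns of the face.

\subsection{Rectangular increments}
From now on, a {\it rectangle} is a set $R=[a,a']\times[b,b']$ whose four corners are vertices. Put
$$
\square w(R)=w(a',b')-w(a',b)-w(a,b')+w(a,b),
$$
and define $\square z(R)$ in the same way.

\begin{prop}(\textbf{two-parameter sewing})\label{rect}
If $K\le K_*$, then for every rectangle $R$,
$$
\max\big(|\square w(R)|,|\square z(R)|\big)\le CK^3\,\Omega(R)^{1/p}.
$$
\end{prop}

\begin{proof}
Let $N$ be the smallest constant that can replace $CK^3$. It is finite, since there are finitely many rectangles and $\Omega$ has positive density. Call a rectangle a {\it strip} if its right side is a single edge. We claim that every strip $R=A\times I$, with $A=[a,a']$ and $I=[b,b']$, satisfies
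\begin{equation}\label{strip}
|\square w(R)|\le C(K^3+K^2N)\,\Omega(R)^{1/p}\mu_2(I)^{1-1/p}.
\end{equation}

Assume this for the moment. By (D1), the $2$-lines through the vertices on the right side of any rectangle cut it into strips. H\"older's inequality extends \eqref{strip} to all rectangles. The mirror estimate holds for $\square z$. Hence $N\le CK^3+CK^2N$, and the proposition follows if $K_*$ is small. By (D2), the proof of \eqref{strip} has three cases.

\smallskip
{\it Case 1: the right side is idle.} Then the left side is idle too, and $\square w(R)=0$.

\smallskip
{\it Case 2: the right side is a $2$-front.} Let $b=b_0<\dots<b_n=b'$ be the heights of the vertices on the left side, with states $u_i=(w_i,z_i)$. Let $m_i=\mu_2([b_{i-1},b_i])$, and let $e_i$ be the defect of the $i$-th edge. Put $\Xi_{i,j}=G_2(u_i,z_j-z_i)$. By \eqref{defect},
$$
\square w(R)=\underbrace{G_2\big(u(a',b),z(a',b')-z(a',b)\big)-\Xi_{0,n}}_{T_1}+\underbrace{\Xi_{0,n}-\sum_i\Xi_{i-1,i}}_{T_2}-\underbrace{\sum_ie_i}_{T_3}.
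$$

For $T_1$, use \eqref{Glip} and Lemma \ref{lines}:
$$
|T_1|\le CK^4\mu_2(I)^{3/p}\mu_1(A)^{1/p}+CK^2\mu_2(I)^{2/p}|\square z(R)|.
$$
By part (a) of $\Omega$ and the definition of $N$, this is at most $C(K^4+K^2N)\Omega(R)^{1/p}\mu_2(I)^{2/p}$, which suffices.

For $T_2$, note that $\Xi$ satisfies the hypothesis of Lemma \ref{sew} up to a factor $CK^3$, by \eqref{Gadd} and Lemma \ref{lines}. So it is enough to show that
\begin{equation}\label{tele}
\mu_2(I)^\theta-\sum_im_i^\theta\le\Omega(R).
\end{equation}
For $0<i<n$, the $2$-line at height $b_i$ ends at an abscissa in $[a,a')$, because the right side of $R$ has no interior vertex. Its endpoint lies strictly below and to the left of the vertex $(a',b')$, hence not on the last staircase. By (D3) it lies on the left side of the face $F_i$ of a $2$-merge. By (D2), neither the horizontal sides of $R$ nor its right side can enter the interior of $F_i$. Therefore $F_i\subset R$.

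Now remove the points $b_1,\dots,b_{n-1}$ from the partition of $I$, in increasing order of the abscissae at which their lines end. Lines that end at the same abscissa are not neighbours there, so ties do not matter. The removal of $b_i$ joins exactly the two intervals that merge in $F_i$. So the left side of \eqref{tele} is the sum of the masses $\gamma$ of the faces $F_i$, and \eqref{tele} follows.

For $T_3$, we show that
\begin{equation}\label{ei}
|e_i|\le CK^3\,\Omega(A\times[b_{i-1},b_i])^{1/p}m_i^{1-1/p}.
\end{equation}
H\"older's inequality then gives the required bound. If the $i$-th edge is a front, then $e_i=0$. If it is idle, then $|e_i|\le CK^3m_i^{3/p}$. In this case the $2$-front of the first string over $[b_{i-1},b_i]$ has abscissa in $(a,a']$, so part (b) of $\Omega$ puts the mass $m_i$ in $A\times[b_{i-1},b_i]$. If the edge is a bridge, then the columns of its face to the right of it lie in $R$, since the right side of $R$ is not a bridge. In this case \eqref{ei} follows from \eqref{bridge} and \eqref{columns}.

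\smallskip
{\it Case 3: the right side is a bridge.} Say $a'=a_j$ in the face $[a_0,a_k]\times I$. If $a\ge a_0$, then $R$ is a union of columns and $\square w(R)$ is the sum of their reflected strengths. So \eqref{columns} applies. If $a<a_0$, cut $R$ at $a_0$. The right part is again a union of columns. The left part consists of two strips whose right sides are the merging fronts, and Case 2 applies to them.
\end{proof}

\subsection{Proof of Theorem \ref{apriori}}
We first show that
\begin{equation}\label{K2V}
K\le2V .
\end{equation}
If $(a,b)$ and $(a',b)$ are vertices, then
$$
w(a',b)-w(a,b)=w(a',0)-w(a,0)+\square w([a,a']\times[0,b]).
$$
Proposition \ref{rect} and Minkowski's inequality give $K_1\le V+CK^3$ when $K\le K_*$, and likewise for $K_2$. Decreasing $K_*$ if necessary, we obtain
\begin{equation}\label{boot}
K\le K_*\quad\Longrightarrow\quad K\le2V .
\end{equation}
It remains to check that $K$ is small at the start, and that one move cannot increase it much.

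Before any move, $|w(a,b)-w(a,0)|$ is at most the sum of $C|\tau|^3$ over the $2$-fronts on the $1$-line $a$. Since $\sum|\tau|^3\le V^3$, we get $K\le V+CV^3\le2V$.

Next suppose that $K\le K_*$, and make one more move. By Lemma \ref{lines} and \eqref{RP}, all states, including the new ones, lie within $CK$ of $u(0,0)$. Consider a sum defining $K_1$. If the move is a crossing or a $1$-merge, the new vertices lie on a single $1$-line. So at most two terms change, and each is at most $(CK)^p$. If it is a $2$-merge, the new vertices form the right end of a single $2$-line, and $w$ is monotone along them. At most one term compares a new vertex with an old one, and the comparisons between new vertices contribute at most $|\sigma|^p\le(CK)^p$. The same holds for $K_2$. Hence the move multiplies $K$ by at most a constant. If $\vep_0$ is small, \eqref{boot} and induction prove \eqref{K2V}.

From now on, $\mu_1$ and $\mu_2$ are the measures of the complete diagram.

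\smallskip
(i) Let $(a,b)$ and $(a',b')$ be vertices of one staircase, with $a\le a'$ and $b'\le b$. By (D1), $(a,b')$ is a vertex. Lemma \ref{lines} gives
$$
|u(a,b)-u(a',b')|^p\le CK^p\big(\mu_1([a,a'])+\mu_2([b',b])\big).
$$
Summing over a partition of the string proves (i).

\smallskip
(ii) Give a $2$-front $\{a\}\times I$ the weight $3-\mu_1([0,a])-\mu_2(I)^{2/p}$, which lies in $[1,3]$. Give a $1$-front the mirror weight. Let $\mathcal G$ be the weighted sum of the absolute strengths in a string.

At a crossing with face $A\times I$, the weight of the $2$-front drops by $\mu_1(A)$. By Lemma \ref{inter}(i), its absolute strength grows by a factor of at most $1+CK^3\mu_1(A)$. The $1$-front behaves in the mirror way. So $\mathcal G$ does not increase.

At a $2$-merge over $I=I'\cup I''$, suppose that $\mu_2(I')\le\mu_2(I)/2$, and let $\tau'$ be the strength over $I'$. The merged front has no more weight than the front over $I''$. It has at least $(1-2^{-2/p})\mu_2(I)^{2/p}$ less weight than the front over $I'$. By Lemma \ref{inter}(ii), $|\sigma|\le CK^2\mu_2(I)^{2/p}|\tau'|$, and $\mathcal G$ changes by at most
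$$
-(1-2^{-2/p})\mu_2(I)^{2/p}|\tau'|+\tfrac92|\sigma|\le-|\sigma|,
$$
provided $\vep_0$ is small. Since $\mathcal G\le3\Sigma$ at the start, (ii) follows.

\smallskip
(iii) Follow a $1$-expansion backwards until it is reflected or belongs to the first string. By Lemma \ref{inter}, before a crossing it was an expansion, and the crossing multiplied its strength by at most $1+C|\tau|^3$. If it came out of a $1$-merge, one incoming front was a shock, so the other was a stronger expansion. We follow that one. The $2$-fronts crossed on the way lie over non-overlapping intervals, so $\sum|\tau|^3\le CK^3$. The total amplification is at most $\exp(CK^3)\le2$. \qed

\section{Front tracking and passage to the limit}\label{sec:ft}

\subsection{Approximate solutions}
Let $v$ be a step function with finitely many jumps and $\sup|v-\bar u|+\|v\|_p\le\vep$. Let $\delta>0$ be small. Solve the Riemann problem at each jump of $v$, and subdivide each expansion of strength $\sigma>\delta$ into $\lceil\sigma/\delta\rceil$ equal parts. This gives a string.

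Each jump of $v$ has become a block whose total variation is at most $C$ times the size of the jump. An increment between states in different blocks is bounded by an increment of $v$ plus the variations of the two end blocks. In a partition, each block is an end block of at most two such increments. So the string has $p$-variation at most $C\|v\|_p$, and $\Sigma\le C\|v\|_1$.

Now let the fronts travel. A $1$-expansion has speed $\lambda_1+\delta w$, and a $2$-expansion has speed $\lambda_2-\delta z$, both evaluated at the right state. By \eqref{mono}, adjacent expansions of one family never collide, and the fronts of a fan separate. A shock has a speed within $\delta$ of its Rankine--Hugoniot speed. For small $\vep$ and $\delta$, all speeds are less than some $L$ in modulus, and all $2$-speeds exceed all $1$-speeds by a fixed amount.

We choose the shock speeds afresh at time $0$ and after each collision time, so that at the next collision time only two fronts meet at any point. This is possible. Among three consecutive fronts meeting at one point, two adjacent ones belong to the same family, so one of the three is a shock. Such a meeting therefore occurs only for a null set of shock speeds.

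When two fronts collide we make the corresponding move, subdividing a reflected expansion as above. Null fronts are kept. Simultaneous collisions are treated one after the other. Any finite number of collisions gives a history, to which Theorem \ref{apriori} applies. In particular, since the leftmost state never changes, all states stay within $C\vep$ of $\bar u$. The cut-offs in $G_i$ are thus inactive.

\begin{lem}(\textbf{global definition})\label{finite}
Only finitely many collisions occur in any bounded time interval.
\end{lem}

\begin{proof}
Suppose that the collision times increase to $T<\infty$. The number of fronts never decreases. It increases only when a reflected front of strength $\sigma$ is subdivided, and then by at most $\sigma/\delta$. By Theorem \ref{apriori}(ii) it is bounded, hence constant near $T$. From then on, every collision produces one $1$-front on the left and one $2$-front on the right.

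Let $x_1(t)\le x_2(t)\le\cdots$ be the positions of the fronts. Call $i$ {\it busy} if fronts $i$ and $i+1$ collide infinitely often before $T$. Take a maximal run $i,\dots,j$ of busy indices. Then $x_{j+1}(t)-x_i(t)\to0$ as $t\uparrow T$. Close to $T$, front $i$ collides only with its right neighbour, so it is eventually a $1$-front. Likewise front $j+1$ is eventually a $2$-front. Then the nonnegative function $x_{j+1}-x_i$ is strictly increasing near $T$, a contradiction.
\end{proof}

Let $u^\delta$ be the resulting piecewise constant function on $[0,\infty)\times\R$.

\begin{lem}(\textbf{uniform bounds})\label{bounds}
For all $s,t\ge0$,
$$
\|u^\delta(t)\|_p\le C\|v\|_p,\qquad\|u^\delta(t)\|_1\le C\|v\|_1,\qquad\int|u^\delta(t,x)-u^\delta(s,x)|^pdx\le C|t-s|\,\|v\|_p^p .
$$
For each convex entropy pair, $\partial_t\eta(u^\delta)+\partial_xq(u^\delta)$ is a measure whose positive part has mass at most $C_\eta\,\delta\|v\|_1$ per unit time.
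\end{lem}

\begin{proof}
The first two bounds are Theorem \ref{apriori}(i) and (ii).

For the third, we may assume by continuity that $0<s<t$ are not collision times. Put $h=t-s$ and $J_x=[x-Lh,x+Lh]$. No front enters the triangle with base $\{s\}\times J_x$ and apex $(t,x)$ through its sides. So the collisions inside it form a history that starts from the string of $u^\delta(s)$ on $J_x$. Fronts that leave the triangle simply take no further part in it. The last string contains the state $u^\delta(t,x)$, and has the same end states as the first. By Theorem \ref{apriori}(i), for almost every $x$,
$$
|u^\delta(t,x)-u^\delta(s,x)|\le C\|u^\delta(s)\|_{p,J_x}.
$$
By superadditivity, $\int\|u^\delta(s)\|^p_{p,J_x}\,dx\le2Lh\|u^\delta(s)\|_p^p$.

Finally, a front of strength $\sigma$ and speed $\dot x$ contributes $[q]-\dot x[\eta]$ per unit time to the entropy measure, where $[\,\cdot\,]$ is the right value minus the left value. For a shock this is at most $C_\eta\delta|\sigma|$, by Lemma \ref{adm} in the appendix. Along an expansion of family $i$ we have $dq=\lambda_i\,d\eta$. Also $|\lambda_i-\dot x|\le C\delta$ there, by Theorem \ref{apriori}(iii). So the same bound holds. Sum over the fronts, using Theorem \ref{apriori}(ii).
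\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $v^n$ be the step function obtained by sampling $u_0$ on $n^{-1}\mathbb Z\cap[-n,n]$, extended by constants. Then $\|v^n\|_p\le\|u_0\|_p$ and $\|v^n\|_1\le\|u_0\|_1$. Since $u_0$ has only countably many discontinuities, $v^n\to u_0$ in $L^1_{loc}$. Choose $\delta_n$ with $\delta_n(1+\|v^n\|_1)\to0$, and let $u^n$ be the corresponding approximate solution.

By superadditivity, $\int|g(x+h)-g(x)|^pdx\le|h|\,\|g\|_p^p$ for every $g\in V^p$. Together with Lemma \ref{bounds}, this allows us to apply the Kolmogorov--Riesz and Arzel\`a--Ascoli theorems. A subsequence converges in $C([0,T];L^1_{loc})$, for every $T$, to a function $u$ with $u(0)=u_0$ and $|u-\bar u|\le C\vep$.

For fixed $t$, a further subsequence converges to $u(t)$ on a set of full measure. On this set $u(t)$ inherits the bounds on the $p$-variation and, if $u_0\in V^1$, on the total variation. So does its right-continuous extension. The second bound in \eqref{mainest} follows from Fatou's lemma.

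By the last part of Lemma \ref{bounds} and the choice of $\delta_n$, the limit satisfies every entropy inequality. Taking for $\eta$ the conserved quantities and their negatives shows that $u$ is a weak solution. \qed

\section{Appendix}

\subsection{Admissibility of shocks under (H)}
The following fact is classical for genuinely nonlinear fields. We include a proof under (H).

\begin{lem}(\textbf{shocks dissipate entropy})\label{adm}
A small shock, travelling at its Rankine--Hugoniot speed $s$, satisfies $[q]-s[\eta]\le0$ for every convex entropy pair.
\end{lem}

\begin{proof}
We treat $1$-shocks. Let $U(\sigma)$ be the Rankine--Hugoniot curve through the left state $U(0)$, written in the conserved variables and parametrised by the increment of $w$. Let $s(\sigma)$ be the speed. Differentiating $f(U)-f(U(0))=s\,(U-U(0))$ gives
\begin{equation}\label{RH}
(Df(U)-s)U'=s'\,(U-U(0)).
\end{equation}
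Put $h=\lambda_1(U)-s$. Multiply \eqref{RH} by the left eigenvectors $\nabla w(U)$ and $\nabla z(U)$ to get
$$
h=s'\sigma(1+O(\sigma)),\qquad(\lambda_2(U)-s)\,\frac{d}{d\sigma}z(U)=O(\sigma)\,s'.
$$
Hence $s'=h/\sigma+O(h)$ and $\frac{d}{d\sigma}z(U)=O(h)$. It follows that
$$
(\sigma h)'=\sigma\,\partial_w\lambda_1(U)+O(1)\,\sigma h .
$$
Since $\partial_w\lambda_1\ge0$, an integrating factor shows that $\sigma h\ge0$. Therefore $s'\ge0$. Now \eqref{RH} and the convexity of $\eta$ give
$$
\frac{d}{d\sigma}\big([q]-s[\eta]\big)=s'\,\big(D\eta(U)(U-U(0))-\eta(U)+\eta(U(0))\big)\ge0 .
$$
As $[q]-s[\eta]$ vanishes at $\sigma=0$, it is nonpositive for $\sigma<0$.
\end{proof}

\end{document}
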